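\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{sharpconj}[theorem]{Sharp Ring Conjecture}
\newtheorem{gluing}[theorem]{Gluing}
\newtheorem{thinning}[theorem]{Thinning}
\newtheorem{twoends}[theorem]{Two-ends Furstenberg}
\newtheorem{projection}[theorem]{Projection}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{On the constant in the Katz--Tao discretized ring conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how large the sum set and product set of an $s$-dimensional set must be at a given scale $\delta$. For every $s<2/3$ we improve the lower bound $\delta^{-5s/2}$ of Ren and Wang for the product of their sizes; when $s\le 9/16$ the new exponent is $23s/9$. For Ahlfors regular sets we obtain the optimal exponent $\min(3s,1+s)$. We also show that for $s\le1/2$ both sets can be as small as $\delta^{-3s/2}$.
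\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The main theorem of Katz and Tao \cite{KT} is the equivalence of three $\delta$-discretized conjectures, on distances, on Furstenberg sets and on rings. Each asks for some power gain over a trivial bound. Bourgain \cite{Bo} proved the ring conjecture, so all three are true, and what remains is the size of the gain. The Furstenberg set problem was solved by Ren and Wang \cite{RW}, following Orponen and Shmerkin \cite{OS}, and a proof of Falconer's distance conjecture has been announced \cite{OA}.

This paper concerns the gain in the ring conjecture. We improve the best known value for general sets and find the optimal value for Ahlfors regular sets. We do not find the optimal value for general sets.

\subsection{Notation}

We write $\#E$ for cardinality and $|E|_\delta$ for the least number of balls of diameter $\delta$ which cover $E$. The parameters $\eps$ and $\delta$ are small, and $\delta$ is chosen last. The constants in $\lesssim$ and $\sim$ may depend on fixed parameters such as $s$, $t$, $\eps$, but not on $\delta$. We write $X\lessapprox Y$ if $X\lesssim\delta^{-C\eps}Y$ for an absolute constant $C$.

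\begin{definition}
A Borel set $A\subset\R$ is \emph{$(\delta,s,K)$-Frostman} if it carries a probability measure $\mu$ with $\mu(I)\le K|I|^s$ for all intervals $I$ of length $|I|\ge\delta$. A finite set $A$ is \emph{$(\delta,s,K)$-Katz--Tao} if $\#(A\cap I)\le K(|I|/\delta)^s$ for all such $I$.
\end{definition}

\subsection{The discretized ring problem}

After a harmless dilation and refinement, the sets in the ring conjecture of \cite{KT} are $(\delta,\frac12,\delta^{-\eta})$-Frostman subsets of $[1,2]$ with $\eta$ small. The conjecture asks for a constant $c_4>0$ such that
\begin{equation}\label{ring}
\max(|A+A|_\delta,|AA|_\delta)\ge\delta^{-\frac12-c_4}.
\end{equation}
Explicit constants were found in \cite{GKZ}, \cite{MO}, \cite{OS}. For sets of dimension $s$, the argument of Elekes \cite{El} and the Furstenberg estimates of \cite{FR}, \cite{RW} give
\begin{equation}\label{elekes}
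|A+A|_\delta\,|AA|_\delta\ge\delta^{-\min(5s/2,\,1+s)+\eps}.
\end{equation}
This is sharp for $s\ge2/3$, and it allows any $c_4<1/8$.

Demeter and O'Regan \cite{DO} and Cushman and O'Regan \cite{CO} went further by allowing the two sets to be measured at different scales. For $s\le1/2$ it is shown in \cite{CO} that either $A+A$ has exponent at least $29s/23$ at scale $\delta$, or $AA$ has this exponent at some coarser scale. With $A-A$ in place of $A+A$ the exponent is $33s/26$. As is noted there, these results do not improve \eqref{elekes}.

\subsection{Limits to growth}

It is asked in \cite{CO} whether the larger of $A+A$ and $AA$ should have dimension $2s$ when $s$ is small. The first part of the following result shows that for the problem at a given scale the answer is no. A set is \emph{Ahlfors $s$-regular} if it is the support of a probability measure which gives mass comparable to $r^s$ to each ball of radius $r\le1$ centred on the set.

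\begin{theorem}\label{examples}
\begin{itemize}
\item[(i)] For $0<s\le1/2$ and all small $\delta$ there is a $(\delta,s,O(1))$-Frostman set $A\subset[1,2]$ for which $A+A$, $A-A$, $AA$ and $A/A$ all have $\delta$-covering number $\lesssim\delta^{-3s/2}$.
\item[(ii)] For $0<s<1$ and $\eps>0$ there is an Ahlfors $s$-regular set $A\subset[1,2]$ with $|A+A|_\delta,\ |AA|_\delta\lesssim\delta^{-(1+s)/2-\eps}$ for all $\delta<1$.
\end{itemize}
\end{theorem}

The set in (i) is the product of an arithmetic progression and an approximate geometric progression, as in the example of Balog and Wooley \cite{BW}. Part (ii) is a regular version of a known example \cite{MO}, whose finite field form appears in \cite{Ga}. Together they suggest the

\begin{sharpconj}\label{conj}
The exponent $\min(5s/2,1+s)$ in \eqref{elekes} can be replaced by $\min(3s,1+s)$. In particular \eqref{ring} holds for all $c_4<1/4$.
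\end{sharpconj}

\subsection{Regular sets}

Call a probability measure $\nu$ on $\R^d$ with support $F$ \emph{$(\sigma,K)$-regular} if $\nu(B(y,r))\le Kr^\sigma$ and $|F\cap B(y,R)|_r\le K(R/r)^\sigma$ for all $y$ and $0<r\le R$. For regular sets of dimension $s\le1/2$, O'Regan \cite{OR} proved that $|A+A|_\delta|AA|_\delta^2\ge\delta^{-4s+\eps}$. This gives Solymosi's exponent $4s/3$ for the larger of the two sets. (See also \cite{OS2} for $A+AA$.) In Section \ref{regular-sec} we prove Conjecture \ref{conj} for regular sets of every dimension.

\begin{theorem}\label{regular}
Let $0<s\le1$, $0<\sigma\le1/2$, $K\ge1$ and $\eps>0$. Suppose that the compact set $A\subset[1,2]$ carries a probability measure $\mu$ with $\mu(I)\le K|I|^s$ for all intervals $I$, and also carries a $(\sigma,K)$-regular measure. Then
\[
|A+A|_\delta\,|AA|_\delta\ge\delta^{-s-2\sigma+\eps}
\]
whenever $\delta$ is small enough in terms of $s,\sigma,K,\eps$. In particular, if $A\subset[1,2]$ is Ahlfors $s$-regular, then for all small $\delta$
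\begin{equation}\label{sharp}
|A+A|_\delta\,|AA|_\delta\ge\delta^{-\min(3s,\,1+s)+\eps}.
\end{equation}
\end{theorem}

The exponent in \eqref{sharp} is optimal for every $s$. For $s\ge1/2$ this follows from Theorem \ref{examples}(ii). For $s\le1/2$, take a self-similar set whose digits form a long arithmetic progression, as in \cite[Section 4]{OR}. Then $|A+A|_\delta\lesssim\delta^{-s-\eps}$, and trivially $|AA|_\delta\lesssim\delta^{-2s}$. In particular, for Ahlfors regular sets the supremum of the admissible $c_4$ in \eqref{ring} is exactly $1/4$.

\subsection{The main result}

With no regularity assumption we have the following. Put
\[
e_+(s):=2s+\min\Big(\frac{5s}9,\frac{1+s}5\Big),\qquad
e_-(s):=2s+\min\Big(\frac{3s}5,\frac13\Big).
\]

\begin{maintheorem}\label{main}
Let $0<s<2/3$ and $\eps>0$. There is an $\eta>0$ such that, for all small $\delta$ and all $(\delta,s,\delta^{-\eta})$-Frostman sets $A\subset[1,2]$,
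\begin{align}
|A+A|_\delta\,|AA|_\delta&\ge\delta^{-e_+(s)+\eps},\label{plus}\\
|A-A|_\delta\,|A/A|_\delta&\ge\delta^{-e_-(s)+\eps}.\label{minus}
\end{align}
In \eqref{plus} one may replace $A+A$ by $A-A$, or $AA$ by $A/A$.
\end{maintheorem}

Both exponents exceed $5s/2$ for all $s<2/3$, so \eqref{elekes} is improved in the whole range where it was not known to be sharp. In \eqref{ring} one may now take any $c_4<5/36$. For $s\le1/2$ the larger of the two sets has exponent at least $23s/18=1.277\ldots s$ in \eqref{plus}, and $13s/10$ in \eqref{minus}. The exponents in \cite{CO} are $1.260\ldots s$ and $1.269\ldots s$. By Frostman's lemma, a bounded Borel set $A\subset\R$ of Hausdorff dimension $s\in(0,2/3)$ also satisfies
\[
\underline{\dim}_B\big((A+A)\times AA\big)\ge e_+(s).
\]

The proof occupies Sections \ref{inc-sec}--\ref{scale-sec}. Its additive part is the third energy argument of Schoen and Shkredov \cite{SS}, which was brought to the discretized setting in \cite{CO}. We run that argument on $A$ and $\ln A$ simultaneously, as Stevens and Warren \cite{SW} did for finite sets, where they obtained the exponent $13/10$ for differences. As in \cite{MO}, we work with entropy.

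The obstacle in the discretized setting is that sum sets may concentrate in short intervals, and then incidence bounds lose powers of $\delta$. We avoid this loss in two steps. First, the incidence bound we need only requires non-concentration of the Cartesian product of the sum set and the product set. Second, Ramsey's theorem and a change of scale let us arrange this non-concentration with exactly the right exponent.

Conjecture \ref{conj} remains open for general sets with $s<2/3$, and our general exponents are still below Solymosi's $4/3$ for finite sets \cite{So}. The proof of Theorem \ref{regular} does not extend to general sets, because the projection theorem it uses fails when the regularity constant is a small power of $1/\delta$ \cite{OrR}.

\section{Basic tools}

We write $H$ for the Shannon entropy of a discrete random variable. The following facts are immediate from the chain rule.

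\begin{gluing}\label{glue}
If $W$ is a function of each of $Y_1,\dots,Y_k$, then
\begin{equation}\label{sub}
H(Y_1,\dots,Y_k)\le\sum_iH(Y_i)-(k-1)H(W).
\end{equation}
If $W$ is a function of $Y$, $W'$ is a function of $Y'$, and $W,W'$ have the same law, then $Y$ and $Y'$ can be coupled so that $W=W'$ and $Y,Y'$ are conditionally independent given $W$. For this coupling
\[
H(Y,Y')=H(Y)+H(Y')-H(W).
\]
\end{gluing}

We say that $Y$ and $Y'$ are then \emph{glued along} $W$.

\begin{thinning}\label{thin}
Let $\delta$ be dyadic, $t>0$ and $K\ge1$. Let $P$ be a finite family of points in the plane, with at most $K(r/\delta)^t$ members in any square of side $r\in[\delta,1]$. Then $P$ has a $\delta$-separated subfamily of size $\gtrsim\#P/K$ with $O((r/\delta)^t)$ members in any such square.
\end{thinning}

\begin{proof}
Take a maximal subfamily $P'$ with at most $(r/\delta)^t$ members in each dyadic square of side $r\in[\delta,1]$. Every other member of $P$ lies in a dyadic square which contains at least $\frac12(r/\delta)^t$ members of $P'$. The maximal such squares are disjoint, so $\#P\le(1+2K)\#P'$. A fixed proportion of $P'$ is $\delta$-separated.
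\end{proof}

We use two deep results. The first is \cite[Theorem 1.5]{WW}, stated in terms of covering numbers. We identify the line $\{X+mY=b\}$ with the point $(m,b)$; all our lines will have $m\sim1$.

\begin{twoends}[Wang and Wu]\label{ww}
Let $0<t<2$, $t^*:=\min(t,2-t)$ and $0<\eps<1$. Let $L$ be a $\delta$-separated set of lines with $O((r/\delta)^t)$ members in each square of side $r\in[\delta,1]$. For each $\ell\in L$ let $Y(\ell)\subset\ell\cap B(0,1)$ be a set of at least $M$ points, separated by $\gtrsim\delta$. Suppose that
\begin{itemize}
\item each segment of length $\delta^\eps$ contains $\lesssim\delta^{\eps^2}\#Y(\ell)$ points of $Y(\ell)$;
\item each segment of length $r\in[\delta,1]$ contains at most $\gamma(r/\delta)^{t^*}$ points of $Y(\ell)$.
\end{itemize}
Then
\[
\Big|\bigcup_{\ell\in L}Y(\ell)\Big|_\delta\gtrsim\delta^{2\eps}\,\gamma^{-1/2}\,\delta^{t/2}M^{3/2}\#L.
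\]
\end{twoends}

The second is \cite[Theorem 1.13]{Or}, in the form given in \cite[Theorem 3.2]{OR}.

\begin{projection}[Orponen]\label{orp}
Let $0<\eps<\sigma\le1$ and $K\ge1$, and let $\Delta$ be small enough in terms of these. Let $\nu$ be a $(\sigma,K)$-regular measure with support $F\subset B(0,2)\subset\R^2$. Let $\omega$ be a probability measure on $S^1$ with $\omega(B(\theta,r))\le Kr^\eps$ for all $\theta,r$. Let $F_\theta$ be the set of $z$ such that the line through $z$ orthogonal to $\theta$ meets the $\Delta$-neighbourhood of $F$ in a set of $\Delta$-covering number at least $\Delta^{-\eps}$. Then $\int\nu(F_\theta)\,d\omega(\theta)\le\eps$.
\end{projection}

\section{Incidences with Cartesian products}\label{inc-sec}

In this section and the next, $\delta$ is dyadic and $A\subset[1,2]$ is $2\delta$-separated. Entropy is taken to base $1/\delta$, and the constants in $O(\eps)$ are absolute. Let $\alpha(x)$ be $x$ rounded down to $\delta\Z$, and put $\beta(x):=\alpha(\ln x)$. Both maps are injective on $A$.

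For $S\subset\delta\Z$ let $n_S(r)$ be the largest number of points of $S$ in an interval of length $r$. We call two sets $S,S'\subset\delta\Z\cap[-5,5]$ a \emph{$(\delta,t,K)$-pair} if
\[
n_S(r)\,n_{S'}(r)\le K(r/\delta)^t\qquad(\delta\le r\le1).
\]
Throughout we write
\[
\tau:=\max(t,\,2t+s-2).
\]
The next estimate is a variant of the incidence theorems of Demeter and Wang \cite{DW} and Demeter and O'Regan \cite{DO}. We derive the form we need from Theorem \ref{ww}.

\begin{proposition}\label{inc}
Let $0<s\le1$, $s\le t<2$ and $K\ge1$. Let $A$ be $(\delta,s,K)$-Katz--Tao, let $S,S'$ be a $(\delta,t,K)$-pair, and let $E\subset(\delta\Z)^2$ be finite. For $p\in S\times S'$ put
\[
A_p:=\{x\in A:p-(\alpha(x),\beta(x))\in E\}.
\]
Then $\sum_p(\#A_p)^{3/2}\lessapprox K^{3/2}\delta^{-\tau/2}\#E$.
\end{proposition}

\begin{proof}
For $p=(c,c')$, the point $z_p(x):=(c-x,e^{-c'}x)$ lies on the line
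\[
\ell_p:=\{X+e^{c'}Y=c\}.
\]
If $x\in A_p$, then $z_p(x)$ is within $O(\delta)$ of the image of $E$ under $(v,v')\mapsto(v,e^{-v'})$. Hence the set $Z:=\{z_p(x):p\in S\times S',\ x\in A_p\}$ has $|Z|_\delta\lesssim\#E$.

We make the usual two-ends reduction. For each $p$ with $A_p\neq\emptyset$, choose an interval $J_p$ whose length is a power of two in $[\delta,1]$ and which maximizes $|J|^{-\eps}\#(A_p\cap J)$. Then $\#(A_p\cap J_p)\ge\delta^\eps\#A_p$, and
\begin{equation}\label{ends}
\#(A_p\cap J)\lesssim(|J|/|J_p|)^\eps\,\#(A_p\cap J_p)\qquad(\delta\le|J|\le|J_p|).
\end{equation}
By dyadic pigeonholing it suffices to show that
\begin{equation}\label{goal}
M^{3/2}\#P\lessapprox K^{3/2}\delta^{-\tau/2}|Z|_\delta,
\end{equation}
where $P$ is the set of $p$ with $|J_p|=\rho$ and $M\le\#(A_p\cap J_p)<2M$.

Take a maximal $\rho$-separated subset of $Z$, and consider the balls $B$ of radius $C\rho$ centred at its points, with $C$ a large constant. They have bounded overlap, and each segment $z_p(J_p)$ lies in one of them. This splits $P$ into sets $P_B$.

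Fix $B$, with centre $(X_0,Y_0)$, and note that $Y_0\sim1$. Rescale $B$ to the unit ball and put $\delta':=\delta/\rho$. The line $\ell_p$ acquires the coordinates
\[
\Big(e^{c'},\ \frac{c-X_0-e^{c'}Y_0}{C\rho}\Big).
\]
Suppose that these lie in a given square of side $r\in[\delta',1]$. Then $c$ and $c'$ are each confined to an interval of length $O(r)$. Once either of them is fixed, the other is confined to an interval of length $O(r\rho)$. The number of such $p$ is therefore
\begin{align*}
&\lesssim\min\big(n_S(r)n_{S'}(r\rho),\,n_{S'}(r)n_S(r\rho)\big)\\
&\le\big(n_S(r)n_{S'}(r)\,n_S(r\rho)n_{S'}(r\rho)\big)^{1/2}
\le K\rho^{-t/2}(r/\delta')^t.
\end{align*}
By Thinning \ref{thin}, some $\gtrsim K^{-1}\rho^{t/2}\#P_B$ of the rescaled lines form a set $L$ as in Theorem \ref{ww}, at scale $\delta'$.

On the line corresponding to $p$ we take the rescaled set $z_p(A_p\cap J_p)$. The first hypothesis of Theorem \ref{ww} follows from \eqref{ends}. Since $A$ is Katz--Tao and $t\ge s$, the second holds with
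\[
\gamma\sim K\delta^{-\max(0,\,s-t^*)}=K\delta^{-(\tau-t)}.
\]
Thus
\[
|Z\cap B|_\delta\gtrapprox K^{-1/2}\delta^{(\tau-t)/2}\,(\delta/\rho)^{t/2}M^{3/2}\cdot K^{-1}\rho^{t/2}\#P_B.
\]
(If $\delta'\sim1$ this is trivial, since then $M\sim1$ and $\#L\lesssim1$.) The powers of $\rho$ cancel, and summing over $B$ gives \eqref{goal}.
\end{proof}

For $\delta\Z$-valued random variables $a,u$ define
\[
\Phi(a,u):=3H(a,u)-H(u)-2H(u-a).
\]

\begin{corollary}\label{ent}
Let $A,S,S'$ be as above, with $K\lessapprox1$. Let $(x,u)$ and $(x',u')$ be random variables in $A\times S$ and $A\times S'$ such that $x$ and $x'$ have the same law. Then
\begin{equation}\label{phiS}
\Phi(\alpha(x),u)+\Phi(\beta(x'),u')\le3s+\tau+O(\eps).
\end{equation}
If $s\le2/3$, and instead $u\in\alpha(A)$ and $u'\in\beta(A)$, then
\begin{equation}\label{phiA}
\Phi(\alpha(x),u)+\Phi(\beta(x'),u')\le5s+O(\eps).
\end{equation}
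\end{corollary}

\begin{proof}
Glue the two pairs along $x=x'$. Put $p:=(u,u')$ and $w:=p-(\alpha(x),\beta(x))$. For each integer $j\ge0$ let $E_j$ be the set of values which $w$ takes with probability in $(2^{-j-1},2^{-j}]$. Let $\mathbf j$ be the random index for which $w\in E_{\mathbf j}$.

We have $\#E_j\le2^{j+1}$, so $\E\log_{1/\delta}\#E_{\mathbf j}\le H(w)+O(\eps)$. Also $\mathbf j$ is a non-negative integer with mean $O(\ln(1/\delta))$, so $H(\mathbf j)=O(\eps)$.

Let $M_j(p)$ be the number $\#A_p$ for the choice $E=E_j$. Given $p$ and $\mathbf j$, the variable $x$ takes at most $M_{\mathbf j}(p)$ values. By Jensen's inequality and Proposition \ref{inc},
\begin{align*}
H(p\mid\mathbf j)+\tfrac32H(x\mid p,\mathbf j)
&\le H(p\mid\mathbf j)+\E\log_{1/\delta}M_{\mathbf j}(p)^{3/2}\\
&\le\E\log_{1/\delta}\sum_{q\in S\times S'}M_{\mathbf j}(q)^{3/2}
\le\tfrac\tau2+H(w)+O(\eps).
\end{align*}
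Removing the conditioning on $\mathbf j$ costs $O(\eps)$, so
\[
3H(x,p)-H(p)-2H(w)\le\tau+O(\eps).
\]
Now $H(x,p)=H(x,u)+H(x,u')-H(x)$ and $H(x)\le s+O(\eps)$. Each of $H(p)$ and $H(w)$ is at most the sum of the entropies of its two coordinates. This proves \eqref{phiS}.

For \eqref{phiA}, note that $\alpha(A),\beta(A)$ form a $(\delta,2s,O(K^2))$-pair, and that $\tau=2s$ when $t=2s$ and $s\le2/3$.
\end{proof}

\section{Arithmetic combinatorics}\label{arith-sec}

Fix two signs $\pm$ and $\pm'$, independently of each other. Given sets $S=-S$ and $S'=-S'$, we say that $x,y\in A$ are \emph{adjacent} if
\[
\alpha(x)\pm\alpha(y)\in S\quad\text{and}\quad\beta(x)\pm'\beta(y)\in S'.
\]
This relation is symmetric. A \emph{triangle} is an ordered triple of pairwise adjacent points.

\begin{proposition}\label{key}
Let $0<s\le2/3$, $s\le t<2$, $0<\eps<1$ and $\theta>0$, and let $\delta$ be small enough in terms of these. Let $A$ be $(\delta,s,\delta^{-\eps})$-Katz--Tao with $\#A\ge\delta^{-s+\eps}$, and let $S,S'$ be a symmetric $(\delta,t,\delta^{-\eps})$-pair. If $A$ contains at least $\theta(\#A)^3$ triangles, then
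\begin{equation}\label{23}
8t+\tau\ge23s-O(\eps).
\end{equation}
If both signs are negative, then also
\begin{equation}\label{13}
4t+\tau\ge13s-O(\eps).
\end{equation}
\end{proposition}

We keep these hypotheses for the rest of the section. Put $h:=\log_{1/\delta}\#S$ and $h':=\log_{1/\delta}\#S'$, so that $h+h'\le t+O(\eps)$. Every $A$-valued random variable has entropy at most $s+O(\eps)$.

\begin{lemma}\label{shape}
Let $(x_1,x_2,x_3)$ and $(x_1',x_2',x_3')$ be random triples in $A^3$, such that $x_i$ and $x_i'$ have the same law for each $i$. Put $a_i:=\alpha(x_i)$ and $a_i':=\beta(x_i')$. Suppose that $a_i\pm a_3\in S$ and $a_i'\pm'a_3'\in S'$ for $i=1,2$. Write
\[
T:=H(a_1,a_2,a_3),\qquad J:=H(a_1,a_2),\qquad D:=H(a_1-a_2),
\]
and define $T',J',D'$ in the same way from the $a_i'$. Then
\[
2(T+T')+(J+J')-(D+D')\le\tfrac{19}2s+t+\tfrac12\tau+O(\eps).
\]
\end{lemma}

\begin{proof}
Put $u_i:=a_i\pm a_3$ for $i=1,2$, and $U:=H(u_1,u_2)$. Define $U'$ similarly. We bound $U+U'$ from below and from above.

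Glue $(a_1,a_2,a_3)$ to a copy $(\tilde a_1,\tilde a_2,\tilde a_3)$ of itself along $(u_1,u_2)$. Then
\[
w:=\tilde a_1-a_1=\tilde a_2-a_2=\mp(\tilde a_3-a_3)
\]
is a function of each pair $(a_i,\tilde a_i)$. By \eqref{sub},
\[
2T-U\le\sum_{i=1}^3H(a_i,\tilde a_i)-2H(w)
=\frac13\sum_{i=1}^3\big(\Phi(a_i,\tilde a_i)+H(\tilde a_i)\big).
\]
Add the corresponding primed inequality, and apply \eqref{phiA} for each $i$. This gives
\begin{equation}\label{lower}
2(T+T')-(U+U')\le7s+O(\eps).
\end{equation}

Next, since $u_1-u_2=a_1-a_2$, we can glue $(u_1,u_2)$ to a copy $(b_1,b_2)$ of $(a_1,a_2)$ along $u_1-u_2=b_1-b_2$. Then $v:=u_1-b_1=u_2-b_2$ is a function of each pair $(b_i,u_i)$. By \eqref{sub},
\begin{align*}
U+J-D&\le\sum_{i=1}^2\Big(H(b_i,u_i)-\tfrac12H(v)\Big)\\
&=\frac14\sum_{i=1}^2\big(\Phi(b_i,u_i)+H(b_i,u_i)+H(u_i)\big)\\
&\le\frac14\sum_{i=1}^2\Phi(b_i,u_i)+\frac s2+h+O(\eps).
\end{align*}
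Add the primed inequality, and apply \eqref{phiS} for each $i$. We get
\[
(U+U')+(J+J')-(D+D')\le\tfrac12(3s+\tau)+s+t+O(\eps).
\]
Adding this to \eqref{lower} proves the lemma.
\end{proof}

\begin{proof}[Proof of \eqref{13}]
Let $(x_1,x_2,x_3)=(x_1',x_2',x_3')$ be a uniformly random triangle. Then $T,T'\ge3s-O(\eps)$, and hence $J,J'\ge2s-O(\eps)$. Since both signs are negative, $a_1-a_2\in S$ and $a_1'-a_2'\in S'$. So $D+D'\le t+O(\eps)$. Lemma \ref{shape} gives
\[
16s-t\le\tfrac{19}2s+t+\tfrac12\tau+O(\eps),
\]
which is \eqref{13}.
\end{proof}

For other signs the difference of a typical pair is not controlled. We shall instead use pairs with a popular difference. Such pairs may be rare, so we first arrange that all pairs have many common neighbours, by dependent random choice (see \cite{FS}).

\begin{lemma}\label{drc}
Let $n:=\#A$. There is a set $A_0\subset A$ containing $\gtrsim_\theta n^2$ adjacent ordered pairs, such that any four points of $A_0$ have at least $\delta^\eps n$ common neighbours in $A$.
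\end{lemma}

\begin{proof}
Let $k:=\lceil5/\eps\rceil$, and let $A_0$ be the common neighbourhood of $k$ independent uniformly random points of $A$. Let $N_1$ be the number of adjacent ordered pairs in $A_0$. Let $N_2$ be the number of quadruples in $A_0^4$ with fewer than $\delta^\eps n$ common neighbours.

The count of triangles and Jensen's inequality give $\E N_1\ge\theta^kn^2$. Since $n\le1/\delta$, we have $\E N_2\le n^4\delta^{\eps k}\le\delta$. So some outcome has $N_1-n^2N_2\ge\frac12\theta^kn^2$. As $N_1\le n^2$, this forces $N_2=0$.
\end{proof}

\begin{proof}[Proof of \eqref{23}]
Let $(x,y)$ be a uniformly random adjacent ordered pair in $A_0$, so that $H(x,y)\ge2s-O(\eps)$. Glue two copies $(x_1,y_1)$, $(x_2,y_2)$ of it along $\alpha(x)\pm\alpha(y)$. Independently, glue two copies $(x_1',y_1')$, $(x_2',y_2')$ along $\beta(x)\pm'\beta(y)$. Finally, choose $x_3=x_3'$ uniformly among the common neighbours of $x_1,x_2,x_1',x_2'$.

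The hypotheses of Lemma \ref{shape} hold. By Lemma \ref{drc} we have $T\ge J+s-O(\eps)$ and $T'\ge J'+s-O(\eps)$. Therefore
\begin{equation}\label{a}
3(J+J')-(D+D')\le\tfrac{11}2s+t+\tfrac12\tau+O(\eps).
\end{equation}

Interchanging $x$ and $y$ preserves their joint law, and changes $\alpha(x)\pm\alpha(y)$ at most by a sign. Hence $H(y_1,y_2)=H(x_1,x_2)=J$. The difference
\[
a_1-a_2=\mp(\alpha(y_1)-\alpha(y_2))
\]
is a function of $(x_1,x_2)$ and also of $(y_1,y_2)$. By Gluing \ref{glue},
\[
4s-h-O(\eps)\le H(x_1,y_1,x_2,y_2)\le2J-D.
\]
The same holds with primes, so
\begin{equation}\label{b}
2(J+J')-(D+D')\ge8s-t-O(\eps).
\end{equation}
On the other hand, $\Phi(a_1,a_2)=3J-H(a_2)-2D$, so \eqref{phiA} gives
\begin{equation}\label{c}
3(J+J')-2(D+D')\le7s+O(\eps).
\end{equation}
Three times \eqref{b}, minus \eqref{c}, is
\[
3(J+J')-(D+D')\ge17s-3t-O(\eps).
\]
Comparing this with \eqref{a} gives \eqref{23}.
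\end{proof}

\section{Proposition \ref{key} implies the Main Theorem}\label{scale-sec}

Fix the signs $\pm$ and $\pm'$. Let $e:=e_-(s)$ if both are negative, and $e:=e_+(s)$ otherwise. Let $2s\le t<e$ and $0<\kappa<1$. The logarithm is bi-Lipschitz on $[1/2,4]$, so it suffices to show that, for $\eta$ and $\delta$ small enough, no $(\delta,s,\delta^{-\eta})$-Frostman set $A\subset[1,2]$ satisfies
\begin{equation}\label{contra}
|A\pm A|_\delta\,|\ln A\pm'\ln A|_\delta\lesssim\delta^{-t+\kappa}.
\end{equation}
Suppose that $A$ is such a set, with Frostman measure $\mu$.

Note that $t<2$. From the definition of $\tau$ we have
\[
t<e_+(s)\iff8t+\tau<23s,\qquad t<e_-(s)\iff4t+\tau<13s.
\]
We can therefore fix $0<\eps<s$ so small that the relevant conclusion of Proposition \ref{key} is false. Fix an integer $m>17/(\kappa\eps)$. After increasing $\delta$ by a bounded factor and doubling $\eta$, we may assume that all the scales $\delta_j:=\delta^{j/m}$ are dyadic. We take the new $\eta$ to be $\kappa\eps/16$. We shall verify the hypotheses of Proposition \ref{key} at one of the scales $\delta_j$, and this will be a contradiction.

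\subsection{Uniform classes}

Consider the dyadic $\delta$-intervals which meet $\{|x\pm y|:x,y\in A\}$. We partition them into at most $(m+1)^m$ classes with the following property. For each class there are numbers $g_0,\dots,g_{m-1}\ge0$ such that every dyadic $\delta_j$-interval meeting the class contains between $\delta^{-g_j}$ and $\delta^{-g_j-1/m^2}$ dyadic $\delta_{j+1}$-intervals meeting the class.

To do this, start with a single class and let $j$ run down from $m-1$ to $0$. At step $j$, split each current class by sorting the $\delta_j$-intervals which meet it, according to the number of their $\delta_{j+1}$-subintervals which meet it. That number lies between $1$ and $\delta^{-1/m}$, so $m+1$ ranges suffice. Later steps move whole $\delta_j$-intervals, and so do not disturb these counts.

Partition the $\delta$-intervals meeting $\{|\ln x\pm'\ln y|:x,y\in A\}$ in the same way, with numbers $g_j'$.

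\subsection{Monochromatic triangles}

Colour each pair $x,y\in A$ by the classes of $|x\pm y|$ and $|\ln x\pm'\ln y|$. The colouring is symmetric, and the number of colours depends only on $m$. By Ramsey's theorem there is an $R=R(m)$ such that any list of $R$ points contains three entries whose three pairs have the same colour.

Apply this to $R$ independent samples from $\mu$. We obtain a colour, which we call red, such that three independent samples are pairwise red with probability at least $2\theta$. Here $\theta>0$ depends only on $m$.

\subsection{The choice of scale}

We select a scale from the branching numbers, in the spirit of \cite{KS}. Let $g_i,g_i'$ belong to the two red classes, and put $G_j:=\sum_{i<j}(g_i+g_i')$. By \eqref{contra} we have $G_m\le t-\kappa/2$. Choose $0\le j\le m$ to minimize $G_j-tj/m$, and put $\Delta:=\delta_j$.

The minimum is at most $-\kappa/2$, while $G_j\ge0$. Hence $j/m\ge\kappa/4$, so that
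\begin{equation}\label{Delta}
\delta^{-1}\le\Delta^{-4/\kappa}.
\end{equation}
Minimality also gives $G_j-G_i\le t(j-i)/m$ for all $i\le j$.

Let $S$ be the set of points of $\Delta\Z$ within $3\Delta$ of the first red class or of its reflection in the origin. Define $S'$ likewise from the second red class. If $\alpha$ and $\beta$ are defined at scale $\Delta$, then every red pair is adjacent in the sense of Section \ref{arith-sec}.

Given $\Delta\le r\le1$, let $i\le j$ be the largest index with $\delta_i\ge r$. Then
\[
n_S(r)n_{S'}(r)\lesssim\delta^{-(G_j-G_i)-2/m}
\le\delta^{-2/m}(\delta_i/\Delta)^t\le\delta^{-4/m}(r/\Delta)^t.
\]
By \eqref{Delta} and the choice of $m$, the sets $S,S'$ form a symmetric $(\Delta,t,\Delta^{-\eps})$-pair.

\subsection{Sampling}

It remains to find a suitable Katz--Tao subset of $A$. Take $n:=\lfloor\Delta^{-s+\eps/2}\rfloor$ independent samples from $\mu$. Call a sample \emph{crowded} if, for some dyadic $r\in[\Delta,1]$, more than $\frac12(r/\Delta)^s$ other samples lie within $2r$ of it.

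By \eqref{Delta} we have $\delta^{-\eta}\le\Delta^{-\eps/4}$. So the expected number of other samples within $2r$ of a given one is $\lesssim\Delta^{\eps/4}(r/\Delta)^s$. By Markov's inequality, a given sample is crowded with probability $\lesssim\Delta^{\eps/4}\ln(1/\Delta)$, which tends to zero with $\delta$.

Hence, for some outcome, at least $\theta n^3$ ordered triples of distinct uncrowded samples are pairwise red. Let $A_1$ be the set of uncrowded samples. It is $2\Delta$-separated and $(\Delta,s,O(1))$-Katz--Tao. It contains at least $\theta(\#A_1)^3$ triangles, and $\#A_1\ge\theta^{1/3}n\ge\Delta^{-s+\eps}$.

Proposition \ref{key} now applies to $A_1,S,S'$ at scale $\Delta$. This contradicts the choice of $\eps$, and proves the Main Theorem. \qed

\section{The Sharp Ring Conjecture for regular sets}\label{regular-sec}

We now prove Theorem \ref{regular}. Like O'Regan \cite{OR}, we rely on Orponen's projection theorem. We apply it to the linearizations of Elekes's configuration, scale by scale, using the local entropy method of Hochman and Shmerkin \cite{HS}. In this section entropy is taken to base $e$, and $[y]_r$ denotes the dyadic cube of side $r$ containing $y$.

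\begin{lemma}\label{projent}
In the setting of Theorem \ref{orp}, let $\Delta$ be dyadic and let $z$ have law $\nu$. Then
\[
\int H([\theta\cdot z]_\Delta)\,d\omega(\theta)\ge(\sigma-2\eps)\ln(1/\Delta)-O_K(1).
\]
\end{lemma}

\begin{proof}
Let $z_0\notin F_\theta$. The points of $F$ in the strip $\{y:[\theta\cdot y]_\Delta=[\theta\cdot z_0]_\Delta\}$ can be covered by $O(\Delta^{-\eps})$ balls of radius $\Delta$. So this strip has measure $O(K\Delta^{\sigma-\eps})$. It follows that
\[
H([\theta\cdot z]_\Delta)\ge(1-\nu(F_\theta))(\sigma-\eps)\ln(1/\Delta)-O_K(1).
\]
Now integrate in $\theta$.
\end{proof}

Let $\nu$ be the $(\sigma,K)$-regular measure on $A$. We may assume $\eps<\min(s,\sigma)$. Let $x,a,b$ be independent, with laws $\mu,\nu,\nu$, and put
\[
z:=(x+a,\ xb)\in(A+A)\times AA.
\]
Let $\Delta$ be a small dyadic number, to be chosen in terms of $s,\sigma,K,\eps$.

\begin{lemma}\label{step}
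If $r=\Delta^j$ with $j\ge1$, then
\begin{multline*}
H([z]_{r\Delta})-H([z]_r)\ge H([x]_{r\Delta})-H([x]_r)\\
+(2\sigma-O_K(\eps))\ln(1/\Delta)-O_{K,\eps}(1).
\end{multline*}
\end{lemma}

\begin{proof}
The triple $\mathcal F:=([x]_r,[a]_r,[b]_r)$ confines $[z]_r$ to $O(1)$ values. So the left-hand side is at least $H([z]_{r\Delta}\mid\mathcal F)-O(1)$.

Condition on $\mathcal F$, and write
\[
x=x_0+r\xi,\qquad a=a_0+r\xi_1,\qquad b=b_0+r\xi_2,
\]
where $x_0,a_0,b_0\in[1,2]$ are the left endpoints of the three intervals. The variables $\xi,\xi_1,\xi_2\in[0,1)$ are independent. Since $r^2\le r\Delta$,
\[
z=(x_0+a_0,\ x_0b_0)+r\,(\xi+\xi_1,\ b_0\xi+x_0\xi_2)+O(r\Delta).
\]
The linear map $(Z_1,Z_2)\mapsto(Z_1,b_0Z_1-Z_2)$ is bi-Lipschitz. Up to an error $O(1)$, the conditional entropy of $[z]_{r\Delta}$ is therefore
\[
H\big([\xi+\xi_1]_\Delta,\ [b_0\xi_1-x_0\xi_2]_\Delta\big)
\ge H([b_0\xi_1-x_0\xi_2]_\Delta)+H\big([\xi+\xi_1]_\Delta\mid\xi_1,\xi_2\big).
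\]
The last term is $H([\xi]_\Delta)+O(1)$. Its average over $\mathcal F$ is $H([x]_{r\Delta})-H([x]_r)+O(1)$.

For the other term, call a dyadic $r$-interval \emph{heavy} if its $\nu$-measure is at least $\eps r^\sigma$. Only $O(Kr^{-\sigma})$ such intervals meet the support of $\nu$, so $[a]_r$ and $[b]_r$ are both heavy with probability $1-O(K\eps)$. Fix two heavy intervals. The law of $(\xi_1,\xi_2)$ is then $(2\sigma,O_{K,\eps}(1))$-regular, and it does not depend on $[x]_r$. Put
\[
\phi(y):=H([b_0\xi_1-y\xi_2]_\Delta)\qquad(1\le y\le2).
\]
Since $r\le\Delta$, we have $\phi(x_0)=\phi(y)+O(1)$ for all $y\in[1,2]$ in the interval $[x]_r$. So the average of $\phi(x_0)$ over $[x]_r$ is $\int\phi\,d\mu+O(1)$.

When $y$ has law $\mu$, the direction of $(b_0,-y)$ lies in any given arc of length $\rho\le1$ with probability $O(K\rho^s)\le O(K\rho^\eps)$. As $2\sigma\le1$, Lemma \ref{projent} applies once $\Delta$ is small enough, and gives
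\[
\int\phi\,d\mu\ge(2\sigma-2\eps)\ln(1/\Delta)-O_{K,\eps}(1).
\]
Averaging over $[a]_r$ and $[b]_r$ completes the proof.
\end{proof}

Choose $\Delta$ so small that the last error term in Lemma \ref{step} is at most $\eps\ln(1/\Delta)$. Sum over $1\le j<m$, and use $H([x]_{\Delta^m})\ge sm\ln(1/\Delta)-\ln K$. We obtain
\[
H([z]_{\Delta^m})\ge(s+2\sigma-O_K(\eps))\,m\ln(1/\Delta)-O_{K,\Delta}(1).
\]
Take $m$ with $\Delta^{m+1}<\delta\le\Delta^m$. The left-hand side is at most $\ln(|A+A|_\delta|AA|_\delta)+O(1)$. Since $\eps$ is arbitrary, this proves the first assertion of Theorem \ref{regular}.

Now let $A$ be Ahlfors $s$-regular. If $s\le1/2$, take $\sigma=s$ and $\nu=\mu$. Suppose $s>1/2$, and let $N$ be a large integer. If $y\in A$ and $r\le1$, then $A\cap B(y,r/2)$ contains $\gtrsim N^{2s}$ points separated by $3N^{-2}r$. So, for $N$ large enough, $B(y,r)$ contains $N$ disjoint closed intervals of radius $N^{-2}r$ centred on $A$. Iterating gives a Cantor subset of $A$ whose natural measure is $(\frac12,K')$-regular for some $K'$. We may thus take $\sigma=1/2$. In both cases we get \eqref{sharp}. \qed

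\section{Examples}

\begin{proof}[Proof of Theorem \ref{examples}(i)]
Let $Q:=\lceil\delta^{-s/2}\rceil$, and put
\[
A:=\Big\{\frac pQ\Big(1+\delta^{1/2}\frac jQ\Big):p,j\in\Z,\ Q\le p\le\tfrac32Q,\ 0\le j<Q\Big\}.
\]
This set consists of $\sim Q$ clusters, at spacing $\sim1/Q$. Each cluster has diameter $\sim\delta^{1/2}$ and consists of $Q$ equally spaced points.

Give $A$ the uniform measure. An interval of length $r\in[\delta^{1/2},1]$ has mass $\lesssim Q^{-1}+r\lesssim r^s$. An interval of length $r\in[\delta,\delta^{1/2}]$ has mass
\[
\lesssim Q^{-2}+Q^{-1}r\delta^{-1/2}\le\delta^s+\delta^{s/2}(r\delta^{-1/2})^s\lesssim r^s.
\]
So $A$ is $(\delta,s,O(1))$-Frostman.

The elements of $A\pm A$ have the form $k/Q+\delta^{1/2}l/Q^2$, with integers $k=O(Q)$ and $l=O(Q^2)$. Up to an error $O(\delta)$, the elements of $AA$ and of $A/A$ have the forms
\[
\frac{pp'}{Q^2}\Big(1+\delta^{1/2}\frac{j+j'}Q\Big)
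\quad\text{and}\quad
\frac p{p'}\Big(1+\delta^{1/2}\frac{j-j'}Q\Big).
\]
In each case there are $O(Q^3)=O(\delta^{-3s/2})$ possibilities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}(ii)]
Let $N$ be a large integer. Put $\lambda:=N^{-1/s}$, $\omega:=\lambda^{(1-s)/2}$ and $\rho_k:=\lambda^k/N$. Thus $\omega$ is small and $\omega^2\rho_k=\lambda^{k+1}$.

Starting from $[1,2]$, we replace each interval of length $\lambda^k$ by $N$ closed intervals of length $\lambda^{k+1}$, as follows. Divide it into $N$ equal parts, of length $\rho_k$. The middle half of each part contains a point of $\frac14\rho_k\Z$; take the interval of length $\omega\rho_k$ centred there. The middle half of this interval contains a point whose logarithm lies in $\frac18\omega\rho_k\Z$; keep the interval of length $\lambda^{k+1}$ centred there.

The limit set $A$ is Ahlfors $s$-regular. For every $k$, the set $A+A$ lies within $\omega\rho_k$ of $\frac14\rho_k\Z$, and $\ln(AA)$ lies within $\lambda^{k+1}$ of $\frac18\omega\rho_k\Z$. Within any interval of length $\lambda^k$, these two sets can therefore be covered by $O(\omega/\lambda)$ and $O(N/\omega)$ intervals of length $\lambda^{k+1}$ respectively. Both $\omega/\lambda$ and $N/\omega$ equal $\lambda^{-(1+s)/2}$.

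By induction, both sets have $\lambda^k$-covering number $\lesssim(C\lambda^{-(1+s)/2})^k$, with $C$ absolute. Now take $N$ so large that $C\le\lambda^{-\eps}$.
\end{proof}

\end{document}
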